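\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\op}{\operatorname}
\newcommand{\vol}{\op{vol}}
\newcommand{\wt}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}

\title{Symplectic embeddings from concave toric domains\\ into K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cristofaro-Gardiner proved that ECH capacities decide whether a concave toric domain embeds into a convex one. We extend this to a much larger class of targets: the complement of any curve in any compact K\"ahler surface, or in any closed symplectic four-manifold with $b^+=1$. For these targets, the volume and Hutchings' alternative ECH capacities are a complete set of obstructions. In nonnegative Kodaira dimension only the volume remains; in particular, every such K\"ahler surface is fully filled by one ball. The proof replaces inflation, which is not available when $b^+>1$, by a duality argument with closed positive currents.
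\end{abstract}

\section{Introduction}

\subsection{The main theorem}

There are few symplectic embedding problems for which a complete list of obstructions is known. A large family of them involves the four-dimensional \emph{toric domains}
\[
X_\Omega=\mu^{-1}(\Omega),\qquad \mu(z_1,z_2)=(\pi|z_1|^2,\pi|z_2|^2),\qquad \Omega\subset\R^2_{\ge0}.
\]
We call $\Omega$ and $X_\Omega$ \emph{concave} if $\Omega$ is the closed region under the graph of a continuous, convex, strictly decreasing function $f:[0,a]\to[0,b]$ with $f(0)=b$ and $f(a)=0$. Ellipsoids, and in particular the balls $B(a)=\{\pi|z|^2\le a\}$, are examples. The main theorem of \cite{CG} says that the ECH capacities of \cite{H1} decide whether the interior of a concave toric domain embeds into the interior of a toric domain with convex $\Omega$.

In this paper we remove the torus action from the target, together with the restriction to rational surfaces that comes with it. Recall that a two-form $\xi$ on an almost complex manifold is \emph{anti-invariant} if $\xi(J\cdot,J\cdot)=-\xi$. If $J$ is compatible with a symplectic form on a closed four-manifold, then the closed anti-invariant forms span a space of dimension at most $b^+-1$, see \cite{DLZ}.

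\begin{definition}\label{def:hodge}
Let $(M,\omega)$ be a closed connected symplectic four-manifold and let $J_0$ be a compatible almost complex structure. The triple $(M,\omega,J_0)$ is of \emph{Hodge type} if the space of closed $J_0$-anti-invariant two-forms has dimension $b^+(M)-1$.
\end{definition}

Every compact K\"ahler surface is of Hodge type, because of the real parts of its holomorphic two-forms. So is every triple with $b^+=1$. For a further example see \S\ref{sec:examples}.

The ECH capacities of a closed manifold are always infinite \cite{Be}. Throughout, $c_k$ therefore denotes the \emph{alternative} ECH capacities of Hutchings \cite{H2}. On concave and convex toric domains these agree with the usual ones \cite{H2,CMM}. We write $\vol=\frac12\int\omega^2$. By a \emph{holomorphic curve} in $M$ we mean a finite union of images of nonconstant holomorphic maps from closed Riemann surfaces; it may be singular, reducible or empty. Our main result is the following.

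\begin{theorem}\label{thm:main}
Let $(M,\omega,J_0)$ be of Hodge type, let $D\subset M$ be a $J_0$-holomorphic curve, and let $X$ be a finite disjoint union of concave toric domains. Then there is a symplectic embedding
\[
\op{int}(X)\to M\setminus D
\]
if and only if $\vol(X)\le\vol(M)$ and $c_k(X)\le c_k(M)$ for all $k$. When $b^+(M)=1$, the volume inequality follows from the others.
\end{theorem}

In particular, the answer does not depend on $D$. By monotonicity, one may also replace $c_k(M)$ by $c_k(M\setminus D)$ in the statement.

\begin{example}
Let $\Omega_2$ be a Delzant polygon which is convex in the sense of \cite{CG}. Let $M$ be its toric surface, and let $D$ be the union of the toric divisors whose edges are not on the axes. Then $M\setminus D=\op{int}(X_{\Omega_2})$, and Theorem~\ref{thm:main} becomes \cite[Thm.~1.2]{CG} for this target. The theorem of \cite{CG} for other convex targets follows by approximation, using \cite[Cor.~1.6]{CG}.
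\end{example}

For most targets, nearly all of the inequalities in Theorem~\ref{thm:main} are redundant. We use the words ``rational'' and ``ruled'' to include blowups.

\begin{theorem}\label{thm:explicit}
Let $M$, $D$ and $X$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(i)]
\item If $M$ is neither rational nor ruled, then $\op{int}(X)$ embeds into $M\setminus D$ if and only if $\vol(X)\le\vol(M)$.
\item If $M$ is ruled over a surface of positive genus, with fiber class $F$, then $\op{int}(X)$ embeds into $M\setminus D$ if and only if $\vol(X)\le\vol(M)$ and $c_1(X)\le\omega(F)$.
\end{enumerate}
\end{theorem}

Part (i) is of interest already for balls.

\begin{corollary}\label{cor:width}
Let $(M,\omega)$ be a compact K\"ahler surface of nonnegative Kodaira dimension, and let $D$ be a complex curve in $M$. Then volume is the only obstruction to packing $M\setminus D$ by finitely many open balls or ellipsoids. In particular, the Gromov width of $M\setminus D$ is $(\int_M\omega^2)^{1/2}$.
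\end{corollary}

We also get an analogue of \cite[Thm.~2.1]{CG}, in terms of the weights recalled in \S\ref{sec:weights}.

\begin{corollary}\label{cor:balls}
Let $M$, $D$ and $X$ be as in Theorem~\ref{thm:main}, and let $(a_i)$ be the weights of $X$. Then $\op{int}(X)$ embeds into $M\setminus D$ if and only if every finite subcollection of the balls $\op{int}(B(a_i))$ embeds disjointly into $M$.
\end{corollary}

\subsection{Idea of the proof and relationship with previous work}

The theorem of \cite{CG} builds on McDuff's work on ellipsoids \cite{M2}. It was extended to disconnected sources in \cite{GU}, to closed toric targets in \cite{CGHMP}, and to convex regions that need not meet the axes in \cite{CMM}. All of these targets live in rational surfaces, and all of the proofs use inflation along curves supplied by Seiberg--Witten theory. Inflation also solves the ball packing problem for closed manifolds with $b^+=1$ \cite{Bi,LL}, and we expect that it could be made to prove the $b^+=1$ case of Theorem~\ref{thm:main}.

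The main new case is $b^+>1$, where the curves needed for inflation do not exist. Here it is known that packings by sufficiently small balls are unobstructed \cite{BHO}. K\"ahler geometry gives embeddings whose size is governed by Seshadri constants; see \cite{MP}, and \cite{Ev} for ellipsoids. These constants are often smaller than the volume bound. For tori and K3 surfaces one can get around this by deforming the complex structure, as Latschev--McDuff--Schlenk \cite{LMS} and Entov--Verbitsky \cite{EV1,EV2} did in proving Corollary~\ref{cor:width} for these surfaces with $D=\emptyset$. This approach cannot work for, say, a product of two curves of high genus and very different areas, since a small fiber through each point survives every deformation.

We deform the complex structure in \emph{nonintegrable} directions instead. By the duality of Sullivan \cite{Su} and Harvey--Lawson \cite{HL}, a symplectic form of the kind we need exists unless it is obstructed by a closed positive current on a blowup of $M$. An extremal such current either has nonnegative self-intersection or is a holomorphic curve. Take $J$ generic and $C^0$-close to $J_0$. Because $J$ is close to $J_0$, the Hodge index inequality almost holds, and so currents of nonnegative self-intersection give no more than the volume obstruction. Because $J$ is generic, the only negative curves that matter are exceptional spheres, and these are controlled by the $c_k$.

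The dichotomy for extremal currents (Theorem~\ref{thm:dichotomy}) is an almost complex substitute for Siu's decomposition. Its analytic core is due to OpenAI, and comes from the recent proof of Donaldson's tamed-to-compatible conjecture \cite{OA1}; see also the application to prescribed cohomology classes in \cite{OA2}. Specifically, the angular estimate \eqref{eq:angular}, and the idea of combining it with a transverse estimate to show that the positive density part of a current is closed, appear in \cite{OA1} in a more general setting. We include a full proof in the case we need. We then divide by the density, so that the regularity theorem of Rivi\`ere--Tian \cite{RT} applies.

\subsection{The remaining case}

One would like to have Theorem~\ref{thm:main} for every closed symplectic four-manifold. We have neither a proof nor a counterexample. Definition~\ref{def:hodge} is used only in Lemma~\ref{lem:hodge}, but that lemma can fail without it. For example, take a minimal surface of general type with a nonzero holomorphic two-form, and add a large multiple of its real part to a K\"ahler form. The resulting symplectic form has $K^2[\omega]^2>\omega(K)^2$, while the canonical class $K$ has a holomorphic representative for every compatible $J$ by \cite{Ta}.

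\section{Weight sequences}\label{sec:weights}

\subsection{Weights and capacities}

We recall the weights of a concave region $\Omega$ from \cite{CCFHR}. The first weight is the largest $a$ such that $\Omega$ contains the triangle $\{x,y\ge0,\ x+y\le a\}$. Removing this triangle leaves a left and a right piece, either of which may be empty. The maps $(x,y)\mapsto(x,x+y-a)$ and $(x,y)\mapsto(x+y-a,y)$ take their closures to concave regions, and the remaining weights of $\Omega$ are the weights of these two regions. The weights of a disjoint union are those of all its components.

For an arbitrary symplectic four-manifold, the capacities $c_k\in[0,\infty]$ are monotone under symplectic embeddings and scale linearly with the form \cite{H2}. For a closed manifold, $c_k(M)$ is the supremum, over compatible $J$ and $k$-tuples of distinct points, of the least area of a $J$-holomorphic curve through the points. If $X$ is a finite union of concave toric domains with weights $(a_i)$, then by \cite[Thm.~1.4]{CCFHR} and \cite{H2},
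\begin{equation}\label{eq:weights}
2\vol(X)=\sum_i a_i^2,\qquad
c_k(X)=\sup\Big\{\sum_i m_ia_i\ \Big|\ m_i\in\Z_{\ge0},\ \sum_i m_i(m_i+1)\le 2k\Big\}.
\end{equation}
We write $\lambda X$ for the union of the corresponding domains $X_{\lambda\Omega}$.

\subsection{Newton polygons and blowups}

An \emph{exponent set} is a finite set $V\subset\Z^2_{\ge0}\setminus\{0\}$ that meets both axes. Put
\[
N(V)=\op{conv}(V)+\R^2_{\ge0},\qquad \Omega_V=\overline{\R^2_{\ge0}\setminus N(V)}.
\]
The region $\Omega_V$ is concave, and the monomials $z^v$ with $v\in V$ vanish simultaneously only at the origin.

\begin{lemma}\label{lem:blowup}
The region $\Omega_V$ has finitely many weights $w_1,\dots,w_n$. There is a sequence $\beta$ of $n$ point blowups of $\C^2$ over the origin, such that the functions $z^v\circ\beta$, $v\in V$, generate the ideal of the divisor $\sum w_iE_i$. Here $E_i$ is the total transform of the $i^{th}$ exceptional curve.
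\end{lemma}

\begin{proof}
The first weight is $w=\min_{v\in V}(v_1+v_2)$. Blow up the origin. In the chart $(z_1,z_2)=(x,xy)$ we have $z^v=x^w\cdot x^{v_1+v_2-w}y^{v_2}$. The set $V'$ of pairs $(v_1+v_2-w,v_2)$ meets both axes. If $0\in V'$, then the right piece of $\Omega_V$ is empty and the new monomials have no common zero. Otherwise $V'$ is an exponent set, and $\Omega_{V'}$ is the concave region made from the right piece. The other chart corresponds in the same way to the left piece. The total area has dropped by $w^2/2\ge1/2$, so we conclude by induction.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\Omega$ be concave and $0<\lambda<\lambda'$. There are an exponent set $V$ and $t>0$ such that $tN(V)\cap\lambda\Omega=\emptyset$ and $t\Omega_V\subset\lambda'\Omega$.
\end{lemma}

\begin{proof}
The set $N=\R^2_{\ge0}\setminus\lambda\Omega$ is convex, relatively open, and stable under adding $\R^2_{\ge0}$. It contains the upper boundary of $\lambda'\Omega$. Each point of this boundary has a relative neighborhood contained in $v+\R^2_{\ge0}$ for some rational $v\in N$. Choose finitely many such $v$ by compactness, and clear denominators.
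\end{proof}

\subsection{Sphere classes}

Call $A\in H_2(M;\Z)$ a \emph{sphere class} if $-K\cdot A\ge2$ and $A$ is represented by a simple $J$-holomorphic sphere for some $\omega$-compatible $J$. Here $K$ is the canonical class, and simple means somewhere injective. The adjunction inequality gives $A^2\ge-K\cdot A-2\ge0$. We set
\[
k(A)=\tfrac12(A^2-K\cdot A)\ge1.
\]
All of the results in the introduction will be deduced from the following statement, whose proof occupies \S\S\ref{sec:forms}--\ref{sec:duality}.

\begin{theorem}\label{thm:key}
Let $M$, $D$ and $X$ be as in Theorem~\ref{thm:main}. Suppose that $\vol(X)\le\vol(M)$, and that $c_{k(A)}(X)\le\omega(A)$ for every sphere class $A$. Then $\op{int}(X)$ embeds symplectically into $M\setminus D$.
\end{theorem}

\section{Embeddings of toric domains and singular forms}\label{sec:forms}

In this section we reduce Theorem~\ref{thm:key} to finding taming forms with a prescribed singularity. The passage from K\"ahler potentials to embeddings goes back to \cite{MP}.

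\subsection{Preliminaries}

We write the proof for $X=X_\Omega$ connected. In general one chooses a point $p$ for each component and performs every local construction at all of these points at once; sums over weights then run over all components.

Fix $p\in M\setminus D$, and a Darboux ball centered at $p$ and disjoint from $D$, in which $J_0(p)$ is the standard complex structure $i$. Fix a cutoff function $\chi$ supported in this ball and equal to $1$ near $p$. In the chart we use $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, so that $\omega=dd^c(\pi|z|^2)$. The curve $D$ is an embedded surface away from a finite set $\op{Sing}(D)$.

We call an almost complex structure $J$ \emph{adapted} if it is $\omega$-compatible, equals $J_0$ at all points of $D$, and equals $i$ near $p$. A \emph{potential} is a finite sum
\[
\psi=\sum_l t_l\log\sum_{v\in V_l}|z^v|^2,
\]
with $t_l\ge0$ and exponent sets $V_l$. We set $N(\psi)=\sum_l t_l\op{conv}(V_l)+\R^2_{\ge0}$.

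\begin{definition}
Let $J$ be adapted and $0<\lambda<1$. A \emph{$\lambda$-pair} for $J$ consists of a potential $\psi$ and a smooth one-form $\gamma$ on $M$, vanishing near $p$ and near $\op{Sing}(D)$, such that $N(\psi)\cap\lambda\Omega=\emptyset$ and the form
\[
\omega+dd^c(\chi\psi)+d\gamma
\]
tames $J$ on $M\setminus\{p\}$.
\end{definition}

A convex combination of $\lambda$-pairs for $J$ is again a $\lambda$-pair. Indeed, taming is a convex condition, and $\R^2_{\ge0}\setminus\lambda\Omega$ is convex because $\Omega$ is concave.

\subsection{From pairs to embeddings}

\begin{proposition}\label{prop:embed}
A $\lambda$-pair determines an isotopy class of symplectic embeddings $\lambda X\to M\setminus D$, compatibly with decreasing $\lambda$. This class is constant along any smooth path $(J_s,\psi_s,\gamma_s)$, $s\in[0,1]$, for which the exponent sets, and the neighborhoods on which $J_s=i$ and $\gamma_s=0$, are independent of $s$.
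\end{proposition}

\begin{proof}
\emph{Step 1.} We smooth the singularity. Choose a closed ball $U$ centered at $p$ on which $\chi=1$, $\gamma=0$ and $J=i$. For $\delta>0$ put
\[
\psi_\delta=\sum_l t_l\log\Big(\delta+\sum_{v\in V_l}|z^v|^2\Big),\qquad
\eta=d^c(\chi\psi_\delta)+\gamma,\qquad \omega'=\omega+d\eta.
\]
The function $\psi_\delta$ is smooth and plurisubharmonic, so $\omega'$ is K\"ahler on $U$. Away from $p$ it converges smoothly to $\psi$ as $\delta\to0$. Hence $\omega'$ tames $J$ on all of $M$ when $\delta$ is small.

\emph{Step 2.} We embed $\lambda X$ into $(U,\omega')$. Write $\pi|z|^2+\psi_\delta=G(|z_1|^2,|z_2|^2)$. The partial derivatives of $G$ satisfy $G_j\ge\pi$, so
\[
\Psi(z)=\big(z_1\sqrt{G_1/\pi},\ z_2\sqrt{G_2/\pi}\big)
\]
is a smooth map $U\to\C^2$. It pulls back $d^c(\pi|z|^2)$ to $\frac1{2\pi}\sum_j|z_j|^2G_j\,d\arg z_j=d^cG$, and so it pulls back the standard symplectic form to $\omega'$. In the coordinates $\log|z_j|^2$, the map $\mu\circ\Psi$ is the gradient of a strictly convex function on a convex set. The same holds on each axis, and $\Psi$ preserves arguments. Thus $\Psi$ is an embedding.

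As $\delta\to0$, the restriction of $\mu\circ\Psi$ to $\partial U$ converges uniformly to
\[
\mu(z)+\sum_l t_l\,\frac{\sum_{v\in V_l}|z^v|^2\,v}{\sum_{v\in V_l}|z^v|^2}\ \in N(\psi).
\]
So for small $\delta$, the set $\Psi(\partial U)$ is disjoint from $\lambda X$. Since $\lambda X$ is connected and contains $\Psi(0)=0$, it lies in $\Psi(\op{int}U)$.

\emph{Step 3.} We apply Moser's argument relative to $D$. The forms $\omega_t=\omega+t\,d\eta$, $t\in[0,1]$, tame $J$. They are therefore nondegenerate on $M$ and on the smooth part of $D$. Also $\eta=0$ near $\op{Sing}(D)$. Using a tubular neighborhood, choose functions $f_t$ that vanish on $D$ and near $\op{Sing}(D)$, such that $\eta+df_t$ vanishes on the $\omega_t$-orthogonal complement of $TD$. The vector field $W_t$ defined by $\iota_{W_t}\omega_t=-\eta-df_t$ is tangent to $D$ and zero near $\op{Sing}(D)$. Its time one flow $\Phi$ preserves $D$ and satisfies $\Phi^*\omega'=\omega$. The desired embedding is $\Phi^{-1}\circ\Psi^{-1}$.

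This embedding depends smoothly on $\delta$ and on $(f_t)$, and the permissible $(f_t)$ form a convex set. Shrinking $U$ or $\lambda$ does not change the formula once $\delta$ is small. Along a path as in the statement, we can choose $U$ and $\delta$ independently of $s$, and $f_t$ smoothly in $s$. This proves the remaining assertions.
\end{proof}

\subsection{Embedding the interior}

We do not know whether the space of embeddings is connected when $b^+>1$. The following is a sufficient substitute.

\begin{proposition}\label{prop:nested}
Let $\lambda_n$ increase to $1$, and let $J_n$, $n\ge1$, be adapted. Suppose that each $J_n$ is joined to $J_{n+1}$ by a smooth path of adapted structures, all equal to $i$ on one neighborhood of $p$, and each admitting a $\lambda_n$-pair. Then $\op{int}(X)$ embeds into $M\setminus D$.
\end{proposition}

\begin{proof}
Fix a $\lambda_n$-pair for each $J_n$, and let $g_n:\lambda_nX\to M\setminus D$ be a resulting embedding. Consider the path from $J_n$ to $J_{n+1}$. It is constant near $p$, so a $\lambda_n$-pair for one structure on the path is a $\lambda_n$-pair for all nearby ones. By a partition of unity on the parameter interval, we get a path of $\lambda_n$-pairs as in Proposition~\ref{prop:embed} that joins our two chosen pairs. Thus $g_{n+1}|_{\lambda_nX}$ is isotopic to $g_n$ in $M\setminus D$.

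Since $\lambda_nX$ is compact and star-shaped, this isotopy extends to a compactly supported Hamiltonian isotopy of $M\setminus D$. Its endpoint $h_n$ satisfies $h_n\circ g_{n+1}=g_n$ on $\lambda_nX$. The embeddings $h_1\circ\dots\circ h_{n-1}\circ g_n$ extend one another, and together they embed $\bigcup_n\lambda_nX=\op{int}(X)$.
\end{proof}

\section{Positive currents}\label{sec:currents}

In this section $(Y,J)$ is any closed almost complex four-manifold. Fix a Hermitian metric $g$, with fundamental form $\omega_g=g(J\cdot,\cdot)$. Let $P\to Y$ be the compact bundle of complex tangent lines. A two-form $\sigma$ defines a function $\sigma(\ell)=\sigma(e,Je)$ on $P$, where $e\in\ell$ is a unit vector. A \emph{positive current} is a functional
\[
T(\sigma)=\int_P\sigma(\ell)\,d\nu,
\]
where $\nu$ is a finite nonnegative Borel measure. We write $\bar\nu$ for the projection of $\nu$ to $Y$. If $T$ vanishes on exact forms, we say that $T$ and $\nu$ are \emph{closed}; then $T$ has a class $[T]\in H_2(Y;\R)$. Integration over a closed holomorphic curve $\Sigma$ is such a current, which we also denote by $\Sigma$.

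\begin{theorem}\label{thm:dichotomy}
Let $T$ be a closed positive current with $[T]^2<0$. Then there are a simple closed connected $J$-holomorphic curve $\Sigma$ and a number $c>0$ such that $T-c\Sigma$ is positive.
\end{theorem}

We will use two results from geometric measure theory.
\begin{itemize}
\item (Allard \cite[\S5.5]{Al}.) A two-dimensional varifold with locally bounded first variation, whose density is positive almost everywhere with respect to its mass, is rectifiable.
\item (Rivi\`ere--Tian \cite{RT}.) A closed integer rectifiable two-current in $Y$, whose oriented tangent planes are almost everywhere complex lines, is a finite sum of closed $J$-holomorphic curves with positive integer multiplicities. The hypothesis in \cite{RT} that $J$ be locally compatible with a symplectic form always holds in dimension four \cite{Le}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
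Below, $r>0$ is small, and constants are independent of $r$ and of the points involved. Steps 3 and 4 follow the strategy of \cite{OA1}.

\emph{Step 1. First variation.} Let $W$ be a vector field, and let $\op{div}_\ell W$ be the trace over $\ell$ of its Levi-Civita derivative. The covariant derivatives of $\omega_g$ are anti-invariant, so they vanish on complex lines. Hence $(\mathcal L_W\omega_g)(\ell)=\op{div}_\ell W$. Since $T$ is closed, Cartan's formula gives
\begin{equation}\label{eq:variation}
\int\op{div}_\ell W\,d\nu=\int(\iota_Wd\omega_g)(\ell)\,d\nu.
\end{equation}

\emph{Step 2. Densities.} Fix $x\in Y$ and put $\rho=d(x,\cdot)$ and $t=\rho/r$. For a line $\ell'$ at a point near $x$, let $\kappa$ be the length of the component of $\nabla\rho$ normal to $\ell'$. Let $\varphi\ge0$ be a smooth nonincreasing function on $[0,\infty)$ that is constant near $0$ and vanishes on $[1,\infty)$. Taking $W=\varphi(t)\rho\nabla\rho$ in \eqref{eq:variation} gives
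\begin{equation}\label{eq:radial}
\int\big(2\varphi(t)+t\varphi'(t)\big)\,d\bar\nu=-\int t|\varphi'(t)|\kappa^2\,d\nu+O(r)\int\varphi(t)\,d\bar\nu,
\end{equation}
with a constant independent of $\varphi$. Define
\[
\Theta_r(x)=r^{-2}\int\varphi\big(d(x,y)/r\big)\,d\bar\nu(y).
\]
The left side of \eqref{eq:radial} is $-r^3\partial_r\Theta_r(x)$, so $e^{Cr}\Theta_r(x)$ is nondecreasing in $r$. Letting $\varphi$ increase to the indicator function of $[0,1)$, we see that $e^{Cr}r^{-2}\bar\nu(B_r(x))$ is nondecreasing. Thus
\begin{equation}\label{eq:growth}
\bar\nu(B_r(x))\le Cr^2,\qquad\text{and}\qquad \Theta(x)=\lim_{r\to0}\frac{\bar\nu(B_r(x))}{\pi r^2}\ \text{ exists for every }x.
\end{equation}

Now fix $\varphi$ with $\int_{\R^2}\varphi(|v|)\,dv=1$. The functions $\Theta_r$ are smooth and uniformly bounded, and they converge pointwise to $\Theta$. Similarly, the left side of \eqref{eq:radial}, divided by $r^2$, tends to $2\pi\Theta(x)\int_0^1(t^2\varphi)'\,dt=0$. Since $\varphi'$ vanishes near $0$, we have $|\varphi'|^2\le Ct|\varphi'|$. Therefore
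\begin{equation}\label{eq:transverse}
r^{-2}\int|\varphi'(t)|^2\kappa^2\,d\nu\longrightarrow0\qquad\text{for every }x.
\end{equation}
By \eqref{eq:growth}, these quantities are also uniformly bounded.

\emph{Step 3. The self-intersection.} Fix a unitary connection on $TY$. For nearby points $x,y$, let $\tau:T_yY\to T_xY$ be its parallel transport along the short geodesic. For lines $\ell$ at $x$ and $\ell'$ at $y$, let $s$ be the sine of the angle between the complex lines $\ell$ and $\tau\ell'$.

The Mathai--Quillen construction (\cite{MQ}, \cite[\S1.6]{BGV}) gives a Thom form on $TY$, supported in the unit disk bundle, of the shape
\[
b(|v|)\,\op{vol}_g(\nabla v)+\mathcal R.
\]
Here $\nabla v$ is the vertical projection of the connection, $b\ge0$ is positive on $[0,\frac12]$, and the curvature terms $\mathcal R$ have degree at most two in the vertical directions. Pull this back by $(x,y)\mapsto(x,v/r)$, where $v=\exp_x^{-1}y$. We obtain a closed four-form on $Y\times Y$ which is Poincar\'e dual to the diagonal, is supported where $|v|\le r$, and equals
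\[
r^{-4}b(|v|/r)\op{vol}_g(\nabla v)+O(r^{-2}).
\]
Its pairing with $T\times T$ is $[T]^2$.

To evaluate it on $\ell\times\ell'$, choose unit vectors $e\in\ell$, $e'\in\ell'$ and $n\perp\ell$ with $\tau e'=\sqrt{1-s^2}\,e+sn$. The map $\nabla v$ sends $(u,u')\in T_xY\oplus T_yY$ to $\tau u'-u$, up to an error $O(|v|)$. After column operations, $\op{vol}_g(\nabla v)(\ell\times\ell')$ is therefore the determinant of four vectors within $O(|v|)$ of $-e,-Je,sn,sJn$. This determinant is $s^2+O(s|v|+|v|^2)$, which is at least $\frac12s^2-C|v|^2$. Hence, for some $c_0>0$,
\[
[T]^2\ \ge\ c_0r^{-4}\iint_{d(x,y)<r/2}s^2\,d\nu\,d\nu\ -\ C\int r^{-2}\,\bar\nu(B_{2r}(x))\,d\bar\nu(x).
\]
By \eqref{eq:growth}, the last integral is bounded and converges to $4\pi\int\Theta\,d\bar\nu$. We draw two conclusions. First,
\begin{equation}\label{eq:angular}
\iint_{d(x,y)<r}s^2\,d\nu\,d\nu\le Cr^4.
\end{equation}
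Second, since $[T]^2<0$, there is $c>0$ with $\bar\nu\{\Theta>c\}>0$.

\emph{Step 4. The density is constant along $T$.} We claim that
\begin{equation}\label{eq:tangential}
\int\big|d\Theta_r|_\ell\big|\,d\nu\longrightarrow0\qquad\text{as }r\to0.
\end{equation}
Fix a line $\ell$ at $x$ and a unit vector $e\in\ell$. Extend $e$ to a constant vector field in normal coordinates at $x$, and put $h=\varphi(\rho/r)$. The first variation formula for the distance gives
\[
d\Theta_r(e)=-r^{-2}\int dh(e)\,d\bar\nu.
\]
Given a line $\ell'$ at $y\in B_r(x)$, split $e(y)=e^\top+e^\perp$ into parts tangent and normal to $\ell'$. Then $|e^\perp|\le C(s+r)$, and the covariant derivative of $e$ is $O(r)$. Also $(\iota_ed\omega_g)(\ell')=(\iota_{e^\perp}d\omega_g)(\ell')$. So \eqref{eq:variation} with $W=he$ yields
\[
\Big|\int dh(e^\top)\,d\nu\Big|\le C\int_{\rho<r}(s+r)\,d\nu.
\]
For the normal part, $|dh(e^\perp)|\le r^{-1}|\varphi'(t)|\,\kappa\,|e^\perp|$. Together, these give
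\[
\big|d\Theta_r|_\ell\big|\le Cr^{-3}\int_{\rho<r}(s+r)\big(|\varphi'(t)|\kappa+r\big)\,d\nu(y,\ell').
\]
Integrate over $(x,\ell)$. By the Cauchy--Schwarz inequality, the left side of \eqref{eq:tangential} is at most
\[
C\Big(r^{-4}\iint_{d(x,y)<r}(s+r)^2\,d\nu\,d\nu\Big)^{1/2}
\Big(r^{-2}\iint_{d(x,y)<r}\big(|\varphi'(t)|\kappa+r\big)^2\,d\nu\,d\nu\Big)^{1/2}.
\]
The first factor is bounded, by \eqref{eq:growth} and \eqref{eq:angular}. The second tends to zero, by \eqref{eq:growth}, \eqref{eq:transverse} and dominated convergence. This proves \eqref{eq:tangential}.

If $f$ is a smooth function on $\R$ and $\gamma$ is a one-form, it follows that
\[
T\big(f(\Theta_r)\,d\gamma\big)=-T\big(f'(\Theta_r)\,d\Theta_r\wedge\gamma\big)\longrightarrow0.
\]
Thus $f(\Theta)T$ is closed. The same then holds for bounded pointwise limits of such $f$.

\emph{Step 5. Finding the curve.} By Step 4, the positive current
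\[
R=\Theta^{-1}\mathbf 1_{\{\Theta>c\}}\,T
\]
is closed. It is nonzero by Step 3, and $T-cR$ is positive. By the differentiation theorem for Radon measures, the mass of $R$ has density exactly $1$ almost everywhere. The measure defining $R$ is a varifold, which has bounded first variation by \eqref{eq:variation} applied to $R$. By Allard's theorem, $R$ is integration with multiplicity one over a rectifiable set whose tangent planes are complex lines. By the theorem of Rivi\`ere--Tian, $R$ is a sum of holomorphic curves. Any simple component $\Sigma$ has the required property.
\end{proof}

\begin{corollary}\label{cor:extreme}
Let $\alpha\in H^2(Y;\R)$. Suppose that $\alpha$ is nonnegative on every closed positive current with $[T]^2\ge0$, and on every simple closed connected $J$-holomorphic curve of negative self-intersection. Then $\alpha$ is nonnegative on every closed positive current.
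\end{corollary}

\begin{proof}
The closed positive currents with $T(\omega_g)=1$ form a weakly compact convex set. If it is nonempty, $\alpha$ attains its minimum there at an extreme point $T$. If $[T]^2<0$, then Theorem~\ref{thm:dichotomy} and extremality show that $T$ is a positive multiple of a simple curve. In either case $\alpha([T])\ge0$.
\end{proof}

\section{Applying duality}\label{sec:duality}

We now return to the setting of Theorem~\ref{thm:key} and construct the pairs required by Proposition~\ref{prop:nested}.

\subsection{Choosing the almost complex structure}

Every $\omega$-compatible $J$ can be written uniquely as $J_0(1+S)(1-S)^{-1}$. Here $S$ is a field of endomorphisms anticommuting with $J_0$, symmetric and of norm less than $1$ for the metric $\omega(\cdot,J_0\cdot)$. Let $U\subset\{\chi=1\}$ be a closed ball centered at $p$. We write $\mathcal J_\epsilon(U)$ for the set of adapted $J$ with $J=i$ on $U$ and $\sup|S|<\epsilon$. This set is convex in the parameter $S$. Since $J_0(p)=i$, it is nonempty for any given $\epsilon$ once $U$ is small.

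\begin{lemma}\label{lem:hodge}
Let $0<\lambda'<1$. There is $\epsilon>0$ such that, for every $U$ and every $J\in\mathcal J_\epsilon(U)$, the class $A$ of any closed positive current on $(M,J)$ satisfies
\[
(\lambda')^2\,[\omega]^2\,A^2\le\omega(A)^2.
\]
\end{lemma}

\begin{proof}
The closed $J_0$-anti-invariant forms are self-dual and pointwise orthogonal to $\omega$. Let $\xi_1,\dots,\xi_{b^+-1}$ be an $L^2$-orthonormal basis for them. Together with $[\omega]$, their classes span a maximal positive definite subspace of $H^2(M;\R)$. Hence
\[
A^2\le\frac{\omega(A)^2}{[\omega]^2}+\sum_j\xi_j(A)^2.
\]
Each $\xi_j$ vanishes on $J_0$-complex lines, so $|\xi_j(\ell)|\le C\epsilon\,\omega(\ell)$ on $J$-complex lines $\ell$. Thus $|\xi_j(A)|\le C\epsilon\,\omega(A)$, and the lemma follows.
\end{proof}

Given $\lambda<1$, we now make the following choices. Fix $\lambda'\in(\lambda,1)$. Take $\epsilon$ as in Lemma~\ref{lem:hodge}, and $V$ and $t$ as in Lemma~\ref{lem:approx}. Let $\beta:\wt M\to M$ be the iterated blowup at $p$ given by Lemma~\ref{lem:blowup}, and put $Z=\beta^{-1}(p)$. Let $a_i=tw_i$ now denote the weights of $t\Omega_V$, and set
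\[
\alpha=\beta^*[\omega]-\sum_ia_i\op{PD}(E_i),\qquad \psi=t\log\sum_{v\in V}|z^v|^2.
\]
Since $t\Omega_V\subset\lambda'\Omega$ and $\vol(X)\le\vol(M)$, we have
\begin{equation}\label{eq:volume}
\sum_ia_i^2\le(\lambda')^2[\omega]^2.
\end{equation}

An adapted $J$ lifts to an almost complex structure $\wt J$ on $\wt M$ for which $\beta$ is holomorphic. We say that $J$ is \emph{$\lambda$-regular} if it lies in $\mathcal J_\epsilon(U)$ for some $U$, and every simple closed connected $\wt J$-holomorphic curve not contained in $Z\cup D$ has nonnegative index. The index of a curve of genus $g$ in class $B$ is the even number $2g-2-2K_{\wt M}\cdot B$.

Any such curve meets the open set $\mathcal U=M\setminus(U\cup D)$. Indeed, otherwise it would lie in $\beta^{-1}(U)$, and its projection to $U\subset\C^2$ would be constant. We may therefore apply the standard transversality theorems for simple curves, with perturbations allowed only in $\mathcal U$; see \cite[\S2.1]{We}. They give the following.
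\begin{enumerate}[(T1)]
\item The $\lambda$-regular structures contain a comeager subset of $\mathcal J_\epsilon(U)$, in the $C^\infty$ topology.
\item Two $\lambda$-regular structures in $\mathcal J_\epsilon(U)$ are joined by a smooth path of $\lambda$-regular structures in $\mathcal J_\epsilon(U)$.
\end{enumerate}
For (T2), note that curves occurring along a generic path have index at least $-1$, hence at least $0$.

\subsection{Positivity on the blowup}

Put $\theta=\omega+dd^c(\chi\psi)$ on $M\setminus\{p\}$. By Lemma~\ref{lem:blowup}, near any point of $Z$ we can write $z^v\circ\beta=f\,u_v$, where $f$ is a local equation for $\sum w_iE_i$ and the holomorphic functions $u_v$ have no common zero. So $\theta$ extends to a smooth closed form $\wt\theta$ on $\wt M$, which near that point is $\beta^*\omega+t\,dd^c\log\sum|u_v|^2$. In particular $\wt\theta$ is semipositive near $Z$. By the Poincar\'e--Lelong formula, $[\wt\theta]=\alpha$.

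\begin{proposition}\label{prop:positive}
If $J$ is $\lambda$-regular, then $\alpha$ is nonnegative on every closed positive current on $(\wt M,\wt J)$.
\end{proposition}

\begin{proof}
We check the hypotheses of Corollary~\ref{cor:extreme}. Write classes on $\wt M$ as $B=A-\sum m_iE_i$ with $A\in H_2(M;\R)$, so that
\[
B^2=A^2-\sum m_i^2,\qquad \alpha(B)=\omega(A)-\sum m_ia_i.
\]

\emph{Step 1.} Suppose that $B$ is the class of a closed positive current and $B^2\ge0$. Since $\beta$ is holomorphic, the pushforward is a closed positive current in class $A$. In particular $\omega(A)\ge0$. By \eqref{eq:volume} and Lemma~\ref{lem:hodge},
\[
\Big(\sum m_ia_i\Big)^2\le\sum a_i^2\sum m_i^2\le(\lambda')^2[\omega]^2A^2\le\omega(A)^2.
\]
Thus $\alpha(B)\ge0$.

\emph{Step 2.} Suppose that $B$ is the class of a simple curve $\Sigma$ of genus $g$, and $B^2<0$. If $\Sigma\subset Z$, then $\alpha(B)\ge0$ because $\wt\theta$ is semipositive there. If $\Sigma\subset D$, then $\alpha(B)=\omega(A)>0$.

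Otherwise $\Sigma$ has nonnegative index, which means $-K_{\wt M}\cdot B\ge1-g$. The adjunction inequality gives
\[
-1\ge B^2\ge2g-2-K_{\wt M}\cdot B\ge g-1.
\]
So $g=0$ and $B^2=K_{\wt M}\cdot B=-1$. Each $E_i$ is an effective divisor supported in $Z$, so $m_i=B\cdot E_i\ge0$ by positivity of intersections. The projection $\beta(\Sigma)$ is a simple $J$-holomorphic sphere in class $A$, with
\[
-K\cdot A=1+\sum m_i,\qquad A^2=\sum m_i^2-1.
\]
If all $m_i$ vanish, then $\alpha(B)=\omega(A)>0$. If not, then $A$ is a sphere class with $2k(A)=\sum m_i(m_i+1)$. By \eqref{eq:weights}, monotonicity, and the hypothesis of Theorem~\ref{thm:key},
\[
\sum m_ia_i\le c_{k(A)}(X_{t\Omega_V})\le c_{k(A)}(X)\le\omega(A).\qedhere
\]
\end{proof}

\subsection{Constructing the forms}

\begin{proposition}\label{prop:pair}
Every $\lambda$-regular $J$ admits a $\lambda$-pair.
\end{proposition}

\begin{proof}
Let $J\in\mathcal J_\epsilon(U)$. Let $P$ be the bundle of complex lines of $(M,J)$, and let $P_p$ be its fiber over $p$.

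\emph{Step 1.} We claim that every closed measure $\nu$ on $P$ satisfies
\begin{equation}\label{eq:strict}
\int_{P\setminus P_p}\theta(\ell)\,d\nu\ge0.
\end{equation}
On $\op{int}(U)$, the current $T$ of $\nu$ is a closed positive $(1,1)$-current in the classical sense, so $T=dd^cu$ for a plurisubharmonic function $u$. The current $dd^c(u\circ\beta)$ is closed and positive, and agrees with $T$ away from $Z$. By the Skoda--El Mir theorem \cite[Ch.~III, \S2]{De}, it stays closed when we discard its part supported on $Z$. So the restriction of $T$ to $M\setminus\{p\}$, extended by zero over $Z$, is a closed positive current $\wt T$ on $\wt M$. The integral in \eqref{eq:strict} is $\wt T(\wt\theta)=\alpha([\wt T])$, and Proposition~\ref{prop:positive} applies.

\emph{Step 2.} Choose $\tau<1$ close enough to $1$ that $N(\tau\psi)\cap\lambda\Omega=\emptyset$, and put
\[
\theta'=\omega+dd^c(\chi\tau\psi)=(1-\tau)\omega+\tau\theta.
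\]
On complex lines over $U\setminus\{p\}$ we have $\theta'\ge\omega$. Let $\chi_j$ be cutoff functions supported in $U$, equal to $1$ near $p$, and decreasing pointwise to the indicator function of $\{p\}$. The functions
\[
h_j=(1-\chi_j)\theta'+\chi_j\omega
\]
are continuous on $P$. They increase to $\theta'$ on $P\setminus P_p$, and equal $\omega$ on $P_p$. By \eqref{eq:strict}, every closed probability measure $\nu$ satisfies
\[
\lim_{j\to\infty}\int h_j\,d\nu\ge(1-\tau)\int\omega\,d\nu>0.
\]
The set of these measures is compact. Hence there is a single $h=h_j$ with $\int h\,d\nu>0$ for all of them.

\emph{Step 3.} There is a smooth one-form $\gamma$ with $h+d\gamma>0$ on $P$. If not, the affine subspace $\{h+d\gamma\}$ of $C^0(P)$ misses the open cone of positive functions. The Hahn--Banach theorem then gives a probability measure $\nu$ with $\int(h+d\gamma)\,d\nu\le0$ for all $\gamma$. Such a $\nu$ is closed and has $\int h\,d\nu\le0$, contradicting Step 2. Since $\theta'\ge h$, the function $\theta'+d\gamma$ has a positive lower bound on $P\setminus P_p$.

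\emph{Step 4.} It remains to make $\gamma$ vanish near each point $q\in\{p\}\cup\op{Sing}(D)$. After subtracting an exact form we have $\gamma(q)=0$, so $|\gamma|\le C|x|$ in coordinates $x$ centered at $q$. On a fixed small punctured ball around $q$, both $\theta'$ and $\theta'+d\gamma$ are at least some $c>0$ on complex lines. For any $\delta>0$, a logarithmic cutoff gives a function $\zeta$ with values in $[0,1]$ which is $0$ near $q$, is $1$ outside this ball, and satisfies $|d\zeta|\le\delta/|x|$. In the ball,
\[
\theta'+d(\zeta\gamma)=(1-\zeta)\theta'+\zeta(\theta'+d\gamma)+d\zeta\wedge\gamma\ \ge\ c-C'\delta
\]
on complex lines. Doing this at each $q$ with $\delta$ small, we obtain a $\lambda$-pair $(\tau\psi,\zeta\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $\lambda_n$ increase to $1$, and make the choices following Lemma~\ref{lem:hodge} for each $\lambda_n$. We may assume that the numbers $\epsilon_n$ decrease. Choose decreasing balls $U_n$ with $\mathcal J_{\epsilon_n}(U_n)\ne\emptyset$. By (T1), there is $J_n\in\mathcal J_{\epsilon_n}(U_n)$ which is $\lambda_n$-regular and, if $n>1$, also $\lambda_{n-1}$-regular. Both $J_n$ and $J_{n+1}$ lie in $\mathcal J_{\epsilon_n}(U_{n+1})$, so by (T2) they are joined in this set by a path of $\lambda_n$-regular structures. Each of these admits a $\lambda_n$-pair by Proposition~\ref{prop:pair}. Now apply Proposition~\ref{prop:nested}.
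\end{proof}

\section{Capacities and volume give sharp obstructions}

\subsection{Sphere classes bound the capacities}

\begin{lemma}\label{lem:spheres}
Let $(M,\omega)$ be a closed connected symplectic four-manifold.
\begin{enumerate}[(i)]
\item If $M$ is neither rational nor ruled, then it has no sphere classes.
\item If $M$ is ruled over a surface of positive genus, then its only sphere class is the fiber class $F$.
\item Every sphere class $A$ satisfies $c_{k(A)}(M)\le\omega(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A simple holomorphic sphere can be perturbed to an immersed symplectic sphere with positive double points. By McDuff's theorem \cite{M1} (see also \cite[Ch.~7]{We}), if such a sphere has $-K\cdot A\ge2$, then $M$ is rational or ruled. This proves (i).

In case (ii), a sphere maps to the base with degree zero, so a sphere class has $A\cdot F=0$. We also have $b^+=1$, $A^2\ge0$ and $F^2=0$, so the light cone lemma shows that $A$ is a multiple of $F$. Then $A^2=0$, so adjunction gives $-K\cdot A=2$, and $A=F$. For every compatible $J$ there is a possibly nodal curve in class $F$ through each point, see \cite{We}. As $k(F)=1$, this also proves (iii) in this case.

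It remains to prove (iii) for rational $M$. We use two standard facts about the Seiberg--Witten invariant $SW$ in the chamber of $\omega$; see \cite[\S4.1]{CG} for a review. First, if $A^2-K\cdot A\ge0$, then by wall crossing at least one of $SW(A)$ and $SW(K-A)$ is nonzero. Second, if $SW(B)\ne0$, then for every compatible $J$ and any $(B^2-K\cdot B)/2$ points, $B$ is represented by a $J$-holomorphic curve with multiplicities passing through those points \cite{Ta}.

Let $A$ be a sphere class, and take $J$ for which $A$ has a simple representative. Since $A^2\ge0$, the class $A$ has nonnegative intersection with every $J$-holomorphic curve. But $(K-A)\cdot A=-2k(A)<0$. Hence $SW(K-A)=0$ and $SW(A)\ne0$. Now (iii) follows from the second fact and the definition of $c_k(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\op{int}(X)$ embeds, then so does $\lambda X$ for each $\lambda<1$, and the inequalities follow from monotonicity and scaling. Conversely, if the inequalities hold, then Lemma~\ref{lem:spheres}(iii) gives $c_{k(A)}(X)\le\omega(A)$ for every sphere class, and Theorem~\ref{thm:key} applies. Finally, the asymptotic formula $c_k^2/4k\to\vol$ holds for $X$ by \cite{H2}, and for closed $M$ with $b^+=1$ by \cite{Be}. This gives the last assertion.
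\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit} and Corollary~\ref{cor:width}]
The conditions are sufficient by Theorem~\ref{thm:key} and parts (i) and (ii) of Lemma~\ref{lem:spheres}. They are necessary by monotonicity and part (iii). The corollary follows because a K\"ahler surface of nonnegative Kodaira dimension is neither rational nor ruled as a symplectic manifold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:balls}]
By \eqref{eq:weights}, the volume and the capacities of $X$ are the suprema of those of the finite unions of the balls $B(a_i)$. Apply Theorem~\ref{thm:main} to $X$, and to these unions with $D=\emptyset$.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{example}\emph{Products of surfaces.}
Let $\Sigma_1$ and $\Sigma_2$ be closed surfaces of positive genus and areas $a$ and $b$, each with finitely many points removed (possibly none). The product is the complement of a union of fibers in a K\"ahler surface with no spheres. So the interior of any concave toric domain of volume $ab$ embeds into $\Sigma_1\times\Sigma_2$. The Gromov width is $\sqrt{2ab}$, however small $a/b$ is. By contrast, the fibers bound the Seshadri constant of the closed product by $\min(a,b)$.
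\end{example}

\begin{example}\emph{Hypersurfaces.}
Let $M\subset\C P^3$ be a smooth surface of degree $d\ge4$, with the Fubini--Study form for which a line has area $1$. Then $\op{int}(B(\sqrt d))$ embeds into $M$, and the image can be chosen to avoid any given algebraic curve.
\end{example}

\begin{example}\emph{A non-K\"ahler target with $b^+>1$.}
The Kodaira--Thurston manifold has $b^+=2$, and a coframe $e^1,\dots,e^4$ with $e^1,e^2,e^3$ closed and $de^4=e^1\wedge e^2$. Declare the coframe orthonormal. The forms
\[
\omega=e^1\wedge e^4+e^2\wedge e^3,\qquad \xi=e^1\wedge e^3-e^2\wedge e^4
\]
are closed, self-dual and pointwise orthogonal. Thus $\xi$ is anti-invariant for the structure $J_0$ determined by $\omega$ and the metric, and the triple is of Hodge type. The manifold is aspherical, so volume is the only obstruction to embedding concave toric domains into it.
\end{example}

\begin{thebibliography}{99}
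\small
\bibitem{Al} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{Be} G. Beiner, \emph{The ECH and alternative ECH capacities of closed symplectic 4-manifolds}, arXiv:2608.19042.
\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.
\bibitem{Bi} P. Biran, \emph{Symplectic packing in dimension 4}, Geom. Funct. Anal. 7 (1997).
\bibitem{BHO} O. Buse, R. Hind and E. Opshtein, \emph{Packing stability for symplectic 4-manifolds}, arXiv:1404.4183.
\bibitem{CCFHR} K. Choi, D. Cristofaro-Gardiner, D. Frenkel, M. Hutchings and V. Ramos, \emph{Symplectic embeddings into four-dimensional concave toric domains}, J. Topol. 7 (2014).
\bibitem{CG} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, with an appendix joint with K. Choi, J. Differential Geom. 112 (2019).
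\bibitem{CGHMP} D. Cristofaro-Gardiner, T. Holm, A. Mandini and A. R. Pires, \emph{On infinite staircases in toric symplectic four-manifolds}, arXiv:2004.13062.
\bibitem{CMM} D. Cristofaro-Gardiner, N. Magill and D. McDuff, \emph{Curvy points, the perimeter, and the complexity of convex toric domains}, arXiv:2506.23498.
\bibitem{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.
\bibitem{DLZ} T. Dr\u{a}ghici, T.-J. Li and W. Zhang, \emph{Symplectic forms and cohomology decomposition of almost complex four-manifolds}, Int. Math. Res. Not. (2010).
\bibitem{EV1} M. Entov and M. Verbitsky, \emph{Unobstructed symplectic packing for tori and hyperk\"ahler manifolds}, arXiv:1412.7183.
\bibitem{EV2} M. Entov and M. Verbitsky, \emph{Unobstructed symplectic packing by ellipsoids for tori and hyperk\"ahler manifolds}, Selecta Math. 24 (2018).
\bibitem{Ev} J. D. Evans, \emph{Weighted Seshadri constants and ellipsoid embeddings}, arXiv:2605.27574.
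\bibitem{GU} J. Gutt and M. Usher, \emph{Symplectically knotted codimension-zero embeddings of domains in $\R^4$}, arXiv:1708.01574.
\bibitem{HL} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983).
\bibitem{H1} M. Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. 88 (2011).
\bibitem{H2} M. Hutchings, \emph{An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA 119 (2022).
\bibitem{LMS} J. Latschev, D. McDuff and F. Schlenk, \emph{The Gromov width of 4-dimensional tori}, Geom. Topol. 17 (2013).
\bibitem{Le} M. Lejmi, \emph{Strict nearly K\"ahler 6-manifolds are not compatible with symplectic forms}, C. R. Math. Acad. Sci. Paris 343 (2006).
\bibitem{LL} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).
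\bibitem{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).
\bibitem{M1} D. McDuff, \emph{Immersed spheres in symplectic 4-manifolds}, Ann. Inst. Fourier 42 (1992).
\bibitem{M2} D. McDuff, \emph{Symplectic embeddings of 4-dimensional ellipsoids}, J. Topol. 2 (2009).
\bibitem{MP} D. McDuff and L. Polterovich, \emph{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).
\bibitem{OA1} OpenAI, \emph{Taming implies compatibility on four-manifolds}, preprint, 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Deforming hypersymplectic four-manifolds to hyperk\"ahler triples}, preprint, 2026, github.com/openai/math.
\bibitem{RT} T. Rivi\`ere and G. Tian, \emph{The singular set of 1-1 integral currents}, Ann. of Math. 169 (2009).
\bibitem{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
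\bibitem{Ta} C. H. Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).
\bibitem{We} C. Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.
\end{thebibliography}

\end{document}
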